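# Einstein Metrics on Weighted Fano Hypersurfaces of Index One

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that every well-formed quasi-smooth Fano hypersurface of index one and dimension at least three in a weighted projective space is K-stable. Its link therefore carries a Sasakian-Einstein metric. This covers every member of the 4442 sporadic families and 48 series of Johnson and Kollár. The same conclusion holds whenever the index is at most half of the smallest weight.

## Introduction

Weighted homogeneous polynomials are among the richest sources of Einstein manifolds. If $f$ has an isolated singularity, its link $L_f$ is a Seifert circle bundle over a hypersurface $\mathcal Z_f$ in a weighted projective space, and a positive Kähler-Einstein orbifold metric on $\mathcal Z_f$ lifts to a Sasakian-Einstein metric on $L_f$. Boyer, Galicki and Nakamaye [BGN] found Einstein metrics on 2-connected 7-manifolds in this way. They drew on the classification of quasi-smooth Fano 3-folds of index one by Johnson and Kollár [JK2]. That classification has 4442 sporadic families and 48 infinite series, but the available estimates produced a metric for only 1936 families.

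This leaves the problem of whether *every* quasi-smooth hypersurface of index one is Kähler-Einstein, and indeed K-stable. For surfaces the answer is yes, the singular cases being treated in [JK1, Ar, CPS]. Fujita [Fu] settled smooth hypersurfaces in ordinary projective space. The 95 terminal families of 3-folds were the subject of a series of papers, among them [KOW, CO]. In arbitrary dimension, Sano and Tasin [ST1, ST2] proved K-stability under divisibility hypotheses on the degree. Campo, Fujita, Sano and Tasin [CFST] proved it when at most two weights exceed one. Here we remove these hypotheses.

**Theorem A:** *Let $n\ge4$, and let $\mathcal Z_f\subset\mathbb P(w_0,\dots,w_n)$ be a well-formed quasi-smooth hypersurface of degree $d$, where $w_0\le\dots\le w_n$. Suppose that the index $I=\sum w_i-d$ satisfies*
$$I=1\qquad\text{or}\qquad 0<2I\le w_0 .$$
*Then $\mathcal Z_f$ is K-stable and admits a Kähler-Einstein orbifold metric, and $L_f$ admits a Sasakian-Einstein metric.*

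No genericity is assumed of $f$. The starting point is the method of the appendix of [BGN], which goes back to [JK1]: cut with weighted coordinate hypersurfaces through a point and compare with the degree. Following Abban and Zhuang [AZ1], we apply it to whole linear series instead of single divisors. As in [AZ2, CFST], the estimates then become statements about barycenters of convex bodies.

Two obstacles remain. One is a coordinate line lying on the hypersurface, where we exploit the turning of the tangent space along the line. The other is the vertex of largest weight, where we split off the tangent divisor. Section 2 localizes the problem, Section 3 contains the estimates, and Section 4 proves Theorem A.

## 2. Links, Slices and the Stability Threshold

Throughout, $n\ge4$ and any $n$ of the weights are relatively prime. The polynomial $f(z_0,\dots,z_n)$ is weighted homogeneous of degree $d>w_n$, and the origin is its only critical point. We write $C_f=\{f=0\}\subset\mathbb C^{n+1}$, and $R=\bigoplus R_m$ for its coordinate ring. Thus $\mathcal Z_f=\operatorname{Proj}R$ and $L_f=C_f\cap S^{2n+1}$.

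**Lemma 2.1:** *For each $j$, the critical locus of $f|_{z_j=0}$ has dimension at most one, and $f|_{z_j=0}$ is irreducible.*

**Proof:** The critical locus is a cone on which $\partial_jf$ vanishes only at the origin, so it has dimension at most one. If $f|_{z_j=0}$ were zero or reducible, this locus would have dimension at least $n-2\ge2$. ∎

In particular $C_f$ contains no coordinate subspace of codimension two. So $\mathbb C^*$ acts freely in codimension one, and $-K_{\mathcal Z_f}=\mathcal O(I)$.

Let $V_\bullet$ be a graded linear series and $v$ a divisorial valuation, with log discrepancy $A(v)$. Put
$$S_m(v)=\frac1{m\dim V_m}\max\sum_i v(g_i),\qquad S(v)=\lim_{m\to\infty}S_m(v),$$
where the maximum is over bases $(g_i)$ of $V_m$. It is attained by any basis adapted to the filtration defined by $v$. Any two filtrations have a common adapted basis [AZ1]. For $R_\bullet$ the limit is taken over sufficiently divisible $m$. We use the following criterion.

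**Theorem 2.2** [FO, BJ, LTW, LT, BG]: *Suppose $I>0$ and there is a $c<1$ such that $I\,S(v)\le c\,A(v)$ for all divisorial valuations on $\mathcal Z_f$, with $S$ computed from $R_\bullet$. Then $\mathcal Z_f$ is uniformly K-stable and has a Kähler-Einstein orbifold metric, and $L_f$ has a Sasakian-Einstein metric.*

We verify the hypothesis on smooth affine models. Assign positive integer degrees to the coordinates of $\mathbb C^k$, where $k\ge3$. For a polynomial $g$, let $\deg g$ and $\operatorname{ord}g$ be the largest and smallest weighted degrees of its monomials.

A *slice* of degree $d$ is a hypersurface $U=\{G=0\}$ containing $0$ as a smooth point, where $G$ is irreducible and $\deg G=d$. Let $V_m(U)\subset\mathbb C[U]$ be the image of the polynomials of degree at most $m$. If $\Pi$ is the product of the degrees of the coordinates, then
$$\dim V_m(U)\sim\frac d\Pi\,\frac{m^{k-1}}{(k-1)!}.\tag{2.3}$$
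Computing $S$ from $V_\bullet(U)$, define
$$\kappa(U)=\sup_v\frac{k\,S(v)}{A(v)},\tag{2.4}$$
where $v$ runs over the divisorial valuations whose center contains $0$. For such $v$ we have
$$v(g)\le A(v)/\operatorname{lct}_0(g)\le \operatorname{mult}_0(g)\,A(v).$$

The definition of $V_\bullet$ and formula 2.3 apply to any reduced hypersurface. For an irreducible one, $V_\bullet$ is a graded linear series containing an ample series, so the following standard facts hold.

(a) Given local coordinates at a smooth point, let $\nu(g)$ be the lexicographically least exponent in the Taylor series of $g$. The sets $\nu(V_m\setminus0)/m$ lie in a convex body $\Delta$, the Okounkov body, and become equidistributed in it. Moreover $(k-1)!\operatorname{vol}\Delta=d/\Pi$ [LM, BC].

(b) For a linearly bounded multiplicative filtration $\mathcal F$, put $\phi(\tau)=\lim\dim\mathcal F^{\tau m}V_m/\dim V_m$. Then $\phi^{1/(k-1)}$ is concave where it is positive [BC].

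(c) Given $\epsilon>0$, there is an $m_0$ such that $S_m(v)\le(1+\epsilon)S(v)$ for all $v$ and all $m\ge m_0$ [BJ, AZ1].

Now let $p\in C_f$ have $j$-th coordinate $1$. The hypersurface $U_p=C_f\cap\{z_j=1\}\subset\mathbb C^n$ is smooth by Euler's identity, and irreducible of degree $d$ by Lemma 2.1. After translating $p$ to the origin, it is a slice with $k=n$.

**Lemma 2.5:** *Suppose there is a $c<n/I$ such that every point of $\mathcal Z_f$ has a representative $p$ as above with $\kappa(U_p)\le c$. Then Theorem 2.2 applies.*

**Proof:** Given $v$, choose $p$ over a point of its center. The map $U_p\to\mathcal Z_f\cap\{z_j\ne0\}$ is a Galois cover, étale in codimension one. So $v$ has an extension $\tilde v$ whose center contains $p$, and $A(\tilde v)=A(v)$.

We have $V_m(U_p)=\bigoplus_{i=0}^{w_j-1}R_{m-i}$. Choose nonzero homogeneous elements $h_0,\dots,h_{w_j-1}\in R$ whose degrees represent all classes modulo $w_j$. For a fixed $m_1$ and divisible $m$, the subspace $\bigoplus h_iR_m\subset V_{m+m_1}(U_p)$ has asymptotically full dimension. Since $\tilde v(h_ig)\ge v(g)$, we get $S(v)\le S(\tilde v)\le cA(v)/n$. ∎

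## 3. The Local Estimates

In this section $U=\{G=0\}\subset\mathbb C^k$ is a slice of degree $d$, and $y$ is a coordinate of degree $u$ with $\partial_yG(0)\neq0$. The other $k-1$ coordinates are then local coordinates on $U$.

We use one elementary inequality twice. Let $\phi\ge0$ be nonincreasing, with $\phi^{1/q}$ concave where it is positive. Suppose a one-sided derivative of $\phi$ at $\tau_0$ is at most $-\gamma<0$. Comparing $\phi^{1/q}$ with its tangent line gives
$$\int_{\tau_0}^\infty\phi\le\frac{q}{q+1}\,\frac{\phi(\tau_0)^2}{\gamma}.\tag{3.1}$$
The next lemma is a variant of an estimate in [AZ2].

**Lemma 3.2:** *Let $\Delta\subset\mathbb R^{k-1}$ be a convex body with barycenter $b$. Suppose it contains a simplex of volume $\theta\operatorname{vol}\Delta>0$ with vertices $0,p_1,\dots,p_{k-1}\in\mathbb R_{\ge0}^{k-1}$. Then $kb\le\theta^{-1}\sum p_i$ in each coordinate.*

**Proof:** Use linear coordinates $\mu_i$ in which the $p_i$ are the standard basis, so that $(k-1)!\operatorname{vol}\Delta=\theta^{-1}$. Put $\phi(\tau)=\operatorname{vol}(\Delta\cap\{\mu_i\ge\tau\})$. By the Brunn-Minkowski inequality, 3.1 applies with $q=k-1$, $\tau_0=0$ and $\gamma=1/(k-2)!$. Therefore
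$$k\mu_i(b)\le\frac k{\operatorname{vol}\Delta}\int_0^\infty\phi\le\theta^{-1}.$$
Since $b=\sum\mu_i(b)p_i$, the lemma follows. ∎

Call the local coordinates $s_1,\dots,s_{k-2},t$, in this order, and their degrees $u_1,\dots,u_{k-2},W$. Let $(b_1,\dots,b_{k-2},b_t)$ be the barycenter of the Okounkov body $\Delta$. Let $\ell>0$ be a lower bound for the degrees of all $k$ coordinates.

**Lemma 3.3:** *We have $\kappa(U)\le k\max(b_1,\dots,b_{k-2},b_t)$. Furthermore:*

1. *$kb_t\le d/(uW)$ and $kb_i\le d/(uu_i)$.*
2. *If $G$ vanishes at $0$ to finite order $N$ along the $t$-axis, then $kb_i\le d/(NW\ell)$.*
3. *Suppose the $t$-axis lies in the smooth locus of $U$. Suppose the largest degree in $t$ of the partial derivatives of $G$ along it is $N\ge1$. Then $kb_i\le 2d/(NW\ell)$ after a linear change of the $s_i$ that preserves their degrees.*

**Proof:** If $\nu(g)=(\alpha_1,\dots,\alpha_{k-1})$, repeated inversion of adjunction gives $\operatorname{lct}_0(g)\ge1/\max\alpha_i$. Apply this to the product of the elements of a basis of $V_m$ adapted to both $v$ and $\nu$. Fact (a) then gives the first assertion.

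Write $\mathbf e_i,\mathbf e_t$ for the standard basis. The body $\Delta$ contains $0$, the points $\mathbf e_i/u_i$, and $\mathbf e_t/W$. Lemma 3.2 with $\theta=u/d$ gives (1).

In case (2) we have $\nu(y)=N\mathbf e_t$. Replacing the last vertex by $N\mathbf e_t/u$ gives $\theta=NW/d$, which proves (2).

In case (3), write
$$G=B_0(t)y+\sum_iB_i(t)s_i+(\text{terms of order at least two in }y,s_1,\dots,s_{k-2}).$$
The polynomials $B_0,\dots,B_{k-2}$ have no common zero. Order the $s_i$ so that $s=s_{k-2}$ has the least degree $u_s$ among them, and add general multiples of $s$ to the others. The coefficient $B$ of $s$ is then prime to $B_0$, and $\max(\deg_t B_0,\deg_t B)=N$.

Functions on $U$ expand as power series in the $s_i$ with coefficients in $\mathbb C[t,B_0^{-1}]$. The first $k-2$ components of $\nu$ depend only on this expansion. To estimate the $b_i$ we may therefore move the origin along the $t$-axis, and assume that $B_0(0)B(0)\ne0$. Then $\nu(y)=\nu(s)=\mathbf e_s$, so $\mathbf e_s/\min(u,u_s)\in\Delta$.

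On $s_1=\dots=s_{k-3}=0$ we have $y=-sB/B_0+O(s^2)$. Hence, for polynomials $Q_i(t)$ with $\deg_tQ_i<N$,
$$\sum_{i=0}^mQ_i\,y^is^{m-i}=s^mB_0^{-m}\sum_{i=0}^mQ_i\,(-B)^iB_0^{m-i}+O(s^{m+1}).$$
The elements $1,t,\dots,t^{N-1}$ are linearly independent over $\mathbb C(B/B_0)$. By a dimension count, the last sum runs through all polynomials of degree less than $N(m+1)$ in $t$. Choose it to be $t^{Nm}$. The left side has weighted degree at most $m\max(u,u_s)+NW$, so letting $m\to\infty$ gives
$$(\mathbf e_s+N\mathbf e_t)/\max(u,u_s)\in\Delta .$$
These two points of $\Delta$, together with $0$ and the $\mathbf e_i/u_i$ for $i\le k-3$, span a simplex with $\theta=NW/d$. Lemma 3.2 gives (3). ∎

Next we dispose of surplus coordinates of degree one. The inequality below is the hyperplane case of the adjunction of [AZ1].

**Lemma 3.4:** *Let $s_1,\dots,s_r$ be coordinates of degree one other than $y$. Substitute $s_i=c_is_1$ for $2\le i\le r$, with general constants $c_i$.*

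1. *An irreducible polynomial $g$ becomes $s_1^\mu g'$, where $\mu$ is the order of vanishing of $g$ along $\{s_1=\dots=s_r=0\}$. The polynomial $g'$ is reduced and prime to $s_1$, and all its irreducible factors involve the same monomials. Both $\deg$ and $\operatorname{ord}$ are preserved by the substitution.*
2. *If $k-r\ge2$, then $U$ becomes a slice $U'$ of degree $d$, and $\kappa(U)\le\max(1,\kappa(U'))$.*

**Proof:** Regard the $c_i$ as variables. The substitution is an isomorphism after inverting $s_1$, so $g'$ is irreducible or constant over $\mathbb C(c_2,\dots,c_r)$. Its factors over the algebraic closure are therefore distinct and conjugate. Specializing gives (1).

For $g=G$ we have $\mu=0$, because $G$ contains the monomial $y$. All factors then vanish at $0$, where their product is smooth, so there is only one. Thus $U'$ is a slice.

For the inequality we may assume $r=2$. Put $x=s_2-c_2s_1$. The $x$-adic filtration of $V_m(U)$ has graded pieces $V_{m-j}(U')$. A basis adapted to this filtration and to $v$ has product $x^Jg$, where $g|_{U'}$ is a product of bases of the graded pieces.

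Put $M=m\dim V_m(U)/k$. Then $J\sim M$ by 2.3. By 2.3 and fact (c),
$$1/\operatorname{lct}_0(g|_{U'})\le(1+o(1))M\kappa(U').$$
Inversion of adjunction gives $1/\operatorname{lct}_0(x^Jg)\le(1+o(1))M\max(1,\kappa(U'))$, as required. ∎

**Lemma 3.5:** *Suppose $k=3$ and all three coordinates have degree one. Let $\beta\le d$, and suppose that $3b_s\le\beta$ after every linear change of the local coordinates $(s,t)$. Then $\kappa(U)\le(d+\beta)/2$.*

**Proof:** Let $\pi$ be the blow-up of $0$, with exceptional curve $E$. Given $v$, choose a point $o\in E$ on its center. Choose $(s,t)$ so that the proper transform $\Gamma$ of $\{s=0\}$ passes through $o$.

Let $\nu(g)=(\alpha_1,\alpha_2)$ and $c=\max(\alpha_1,(\alpha_1+\alpha_2)/2)$. We claim that $v(g)\le cA(v)$. This is clear if $\operatorname{mult}_0g\le c$. Otherwise $c^{-1}\pi^*\operatorname{div}g-E$ is effective. It contains $\Gamma$ with coefficient $\alpha_1/c\le1$, and the rest of it meets $\Gamma$ at $o$ with multiplicity $(\alpha_1+\alpha_2)/c-1\le1$. So it is log canonical at $o$, which proves the claim.

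Apply the claim to the product of a basis adapted to $v$ and $\nu$, and use $3b_t\le d$ from Lemma 3.3. ∎

Our last estimate treats the tangent divisor $\{y=0\}$ separately from the rest of the linear series.

**Lemma 3.6:** *Suppose $u=1$, and write $k=q+2$. Suppose the degrees of the other coordinates $x_0,\dots,x_q$ have sum $\sigma<d$, and that exactly $\varepsilon\le1$ of these degrees equal one. Assume the following about $h=G|_{y=0}$:*

1. *$h$ is reduced of degree $d$;*
2. *the pair $(\mathbb C^{q+1},\operatorname{div}h)$ is log canonical outside a finite set;*
3. *every irreducible factor $p$ of $h$ satisfies $\deg p\le\rho\operatorname{ord}p$.*

*Then*
$$\kappa(U)\le\frac d\sigma+\frac{q-1+2^\varepsilon\rho}2 .$$

**Proof:** Put $H=\{h=0\}$ and $\gamma=\operatorname{lct}_0(h)$. We first show that $\gamma\ge\sigma/d$, by the connectedness argument used in [CP]. Compactify $\mathbb C^{q+1}$ to $\mathbb P(1,\deg x_0,\dots,\deg x_q)$, with divisor $D_\infty$ at infinity. Suppose $\gamma<\sigma/d$. Then $-(K+D_\infty+\gamma\overline H)$ is ample. The non-klt locus contains $D_\infty$ and has $0$ as an isolated point. This contradicts the Kollár-Shokurov connectedness theorem [KM]. Near $0\in U$ the function $y$ is a unit times $h$, so
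$$v(y)\le\frac d\sigma A(v).\tag{3.7}$$

Next we bound multiplicities on $H$. Give $x_i$ the auxiliary weight $\lambda_i=\max(2,\deg x_i)$. Let $\mathfrak a_\tau$ be the ideal generated by the monomials of $\lambda$-weight at least $\tau$.

Let $H_p=\{p=0\}$ be a component of $H$, and let $\lambda(p)\ge\operatorname{ord}p$ be the least $\lambda$-weight of a monomial of $p$. The ring $\mathbb C[H_p]/\mathfrak a_\tau$ has dimension asymptotic to $\lambda(p)\tau^q/(q!\prod\lambda_i)$. For $\tau\le m$, the space $V_m(H_p)$ surjects onto it. So the function in fact (b) satisfies
$$\phi(\tau)=1-\theta\tau^q\quad(0\le\tau\le1),\qquad \theta^{-1}=\frac{2^\varepsilon\deg p}{\lambda(p)}\le2^\varepsilon\rho .$$
Applying 3.1 at $\tau_0=1$ gives
$$(q+1)\int_0^\infty\phi\le q+1-\theta+\frac{(1-\theta)^2}\theta=q-1+\frac1\theta .$$

The space $V_l(H)$ embeds in $\bigoplus_pV_l(H_p)$ with asymptotically full dimension. A function of multiplicity $\mu$ at $0\in U$ restricts to an element of $\mathfrak a_{2\mu}$ on each $H_p$. Hence, if functions on $U$ restrict to a basis of $V_l(H)$, their average multiplicity at $0$ is at most
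$$(1+o(1))\,l\,\frac{q-1+2^\varepsilon\rho}{2(q+1)}.\tag{3.8}$$

Finally, take a basis of $V_m(U)$ adapted to $v$ and to the $y$-adic filtration. Its elements have the form $y^jg$, where for each $j$ the functions $g$ restrict to a basis of $V_{m-j}(H)$. By 2.3, the average of $j$ is asymptotic to $m/k$, and that of $m-j$ to $m(q+1)/k$. Now
$$v(y^jg)\le jv(y)+\operatorname{mult}_0(g)A(v),$$
so 3.7 and 3.8 give the result. ∎

## 4. The Proof of Theorem A

If all the weights equal one, then $I=1$ and the theorem is due to Fujita [Fu]. We exclude this case from now on. We shall show that $\kappa(U_p)<n/I$ at a representative $p$ of every point. For fixed weights our bounds take only finitely many values, so Lemma 2.5 will finish the proof.

Since $I\le w_0$, the degree $d$ exceeds the sum of any two of the weights. We also have
$$\frac d{w_0w_n}<\frac nI.\tag{4.1}$$
If $2I\le w_0$, this follows from $d<(n+1)w_n$. Otherwise $I=w_0=1$ and $d=w_1+\dots+w_n\le nw_n$. Equality would give $w_1=\dots=w_n$, and well-formedness would then force all the weights to be one.

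Let $P_l$ be the $l$-th standard basis vector of $\mathbb C^{n+1}$. If $P_l\in C_f$, quasi-smoothness provides a monomial $z_l^cz_i$ of $f$ with $i\ne l$. Necessarily $c\ge2$. In particular, $P_n\in C_f$ implies $d>2w_n$.

**Lemma 4.2:** *Consider $U_p\subset\{z_j=1\}$, and take for $t$ the translate of $z_l$. If the $t$-axis lies in $U_p$, then $P_l\in C_f$. If moreover $P_n\in C_f$, then Lemma 3.3(3) gives $nb_i<n/I$.*

**Proof:** Rescaling points of the axis as $t\to\infty$ shows that $P_l\in C_f$. Let $z_l^cz_i$ be as above. Then $\partial_if$ has degree $c$ in $t$ along the axis. By Euler's identity, $\partial_jf$ is a constant linear combination of the other partial derivatives there. So $N\ge c$, whether or not $i=j$.

If $P_n\in C_f$, then $Nw_l\ge d-w_i>d/2$. Thus $nb_i<4/w_0\le n/I$. ∎

**Lemma 4.3:** *Every point of $\mathcal Z_f$ other than $[P_n]$ has a representative $p$ with $\kappa(U_p)<n/I$.*

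**Proof:** Use a slice $z_j=1$ with $j\ne n$. If $\partial_nf(p)\ne0$, take for $y$ the translate of $z_n$, and apply Lemma 3.3(1) and 4.1.

Otherwise some other coordinate serves as $y$, and we take for $t$ the translate of $z_n$. Then $nb_t<n/I$ by Lemma 3.3(1) and 4.1. If the $t$-axis is not in $U_p$, then $nb_i<n/I$ by Lemma 3.3(2) and 4.1. If it is in $U_p$, Lemma 4.2 applies. ∎

It remains to treat $p=P_n$, assuming that it lies on $C_f$. Write $w=w_n$, and let $U=\{G=0\}$ be the slice $z_n=1$.

Write $d=aw+u$ with $1\le u\le w$. The coefficient of $z_n^a$ in $f$ contains a variable of weight $u$ linearly. After a weighted homogeneous change of coordinates, this coefficient is a variable $y$. Then $h=G|_{y=0}$ satisfies
$$\operatorname{ord}h\ge w+u.\tag{4.4}$$

Call the remaining variables $x_1,\dots,x_{n-1}$. Let $\sigma$ be the sum of their weights and $W$ the largest of these weights. Then
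$$\sigma=(a-1)w+I\le(n-1)W,\qquad 2\le a\le n-1,\qquad d\le2\sigma-2I+u.\tag{4.5}$$

**Lemma 4.6:** *We have $\kappa(U)<n/I$, unless $I=u=1$ and $d\ge nW$.*

**Proof:** Take for $t$ one of the $x_i$ of weight $W$. If the $t$-axis lies in $U$, then $nb_i<n/I$ by Lemma 4.2. If not, then $NW\ge w+u$ by 4.4, and Lemma 3.3(2) gives $nb_i<a/w_0<n/I$.

It is therefore enough to have $Id<nuW$. If $u\ge2I$, then 4.5 gives $Id/(uW)<n-1+I/W\le n$. If $u<2I$, the hypothesis of Theorem A forces $I=u=1$. ∎

From now on we assume that
$$I=u=1,\qquad nW\le d=aw+1=\sigma+w\le2\sigma-1,\tag{4.7}$$
and we must prove that $\kappa(U)<n$.

By Lemma 2.1, $h$ has degree $d$, and $H=\{h=0\}$ has finitely many singular points. It is also irreducible. Indeed, $f|_{y=0}$ is irreducible, so the $w$-th roots of unity permute the components of $H$ transitively. All components therefore pass through $0$. This is an isolated singular point and $\dim H\ge2$, so there is only one component.

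Let $r$ be the number of the $x_i$ that have weight one. There are three cases.

**Lemma 4.8:** *If $r=0$, then $\kappa(U)<n$.*

**Proof:** Apply Lemma 3.6 with $q=n-2$, $\varepsilon=0$ and $\rho=d/(w+1)<a\le n-1$. Since $d<2\sigma$, we get
$$\kappa(U)<2+\frac{(n-3)+(n-1)}2=n.\qquad∎$$

**Lemma 4.9:** *If $0<r<n-1$, then $\kappa(U)<n$.*

**Proof:** Let $s_1,\dots,s_r$ be those $x_i$ that have weight one. Let $x$ stand for the other $q=n-1-r$ of them, and let $Q$ be the sum of their weights. Thus $\sigma=Q+r$ and $2q\le Q\le qW$.

If $q=1$, then 4.7 gives $(n-2)W\le2n-5$, which contradicts $W\ge2$. So $q\ge2$. By 4.5 and 4.7,
$$(a-1)w=Q+r-1,\qquad w\ge nW-\sigma\ge(r+1)W-r\ge2W+r-2.\tag{4.10}$$

*Suppose $r=1$*, so that $n=q+2$. Lemma 3.6 with $\varepsilon=1$ and $\rho=d/(w+1)$ gives
$$\kappa(U)\le2+\frac w{Q+1}+\frac Q{w+1}+\frac{q-1}2 .$$
If $a\ge3$, then $w/(Q+1)<1/2$ and $Q/(w+1)\le q/2$ by 4.10, so $\kappa(U)<n$. If $a=2$, then $w=Q$. Both of these fractions are then less than one, which suffices when $q\ge3$.

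If $a=q=2$, then $4W\le d=2Q+1$ forces $Q=2W$. The weights are $(1,1,W,W,2W)$ and $d=4W+1$. On the 3-dimensional space $y=s_1=0$, only the partial derivatives of $f$ in $y$ and $s_1$ can be nonzero. They have a common zero other than the origin, so this case does not occur.

*Suppose $r\ge2$.* Make the substitution of Lemma 3.4. It produces a slice $U'$, and turns $h$ into $h'=s_1^\mu h''$. We check the hypotheses of Lemma 3.6 for $U'$.

Since $H$ has isolated singularities, $\mu\le1$. So $h'$ is reduced of degree $d$. The factors of $h''$ all involve the same monomials, so each of them satisfies
$$\frac{\deg p}{\operatorname{ord}p}\le\frac{d-\mu}{w+1-\mu}\le a .$$
For the factor $s_1$ this ratio is one. Hence we may take $\rho=a$.

For log canonicity, regard $h'$ as a function of $(c_2,\dots,c_r,s_1,x)$. Consider a zero of $h'$ lying over a smooth point of $H$. If $s_1\ne0$, then $h'$ is smooth there. Near $s_1=0$ we have
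$$h'=h_0(x)+s_1\Big(B_1(x)+\sum_{i\ge2}c_iB_i(x)\Big)+O(s_1^2),$$
where $h_0$ and $B_i$ are the restrictions of $h$ and $\partial h/\partial s_i$ to $s_1=\dots=s_r=0$.

At a singular point with $s_1=0$, both $dh_0$ and the bracket vanish. Smoothness of $H$ then gives $B_i\ne0$ for some $i\ge2$. The restriction of $h'$ to the $(s_1,c_i)$-plane has a node, so $\operatorname{div}h'$ is log canonical at the point. Restricting to general $c$, we find that $\operatorname{div}h'$ is log canonical outside a finite set.

Lemma 3.6 now gives
$$\kappa(U')\le\frac d{Q+1}+\frac{q-1}2+a .$$
By 4.10 we have $2(a-1)W\le Q+1\le qW+1$, so $a\le1+q/2$. Also $d\le2Q+2r-1$ and $Q\ge4$. Therefore
$$\kappa(U')\le q+\frac52+\frac{2r-3}5<q+r+1=n,$$
and Lemma 3.4 completes the proof. ∎

The last case, in which only one weight exceeds one, is contained in [CFST]. We include a short proof.

**Lemma 4.11:** *If $r=n-1$, then $\kappa(U)<n$.*

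**Proof:** Here $w\ge2$, $(a-1)w=n-2$ and $5\le d=n-1+w\le2n-3$. Replace the $x_i$ by general linear forms in $y,x_1,\dots,x_{n-1}$. Use Lemma 3.4 to cut $U$ down to a surface $U'$ with coordinates $y,s,t$. The corresponding section of $C_f$ is smooth away from the origin. Off the $z_n$-axis this is Bertini's theorem, and on that axis it follows from the monomial $z_n^ay$.

Consider any linear choice of $(s,t)$. If the $t$-axis is not in $U'$, then $3b_s\le d/(w+1)$ by 4.4 and Lemma 3.3(2). If it is in $U'$, smoothness of the section forces the monomial $t^{d-1}y$ or $t^{d-1}s$ to appear. Lemma 3.3(3) then gives $3b_s\le2d/(d-1)\le5/2$.

We have $d+5/2<2n$, and
$$d+\frac d{w+1}=n+w+\frac{n-2}{w+1}<n+w+a-1\le2n-1 .$$
So $\kappa(U')<n$ by Lemma 3.5. ∎

Lemmas 4.3, 4.6, 4.8, 4.9 and 4.11 cover every point of $\mathcal Z_f$. This proves Theorem A. ∎

## 5. Some Comments on the Links

Taking $n=4$ in Theorem A gives

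**Corollary 5.1:** *Every quasi-smooth member of the 4442 sporadic families and the 48 series of [JK2] is K-stable, and its link is a 2-connected Sasakian-Einstein 7-manifold.*

For $n=5$, the theorem applies in the same way to the anticanonically embedded 4-folds classified in [BK].

As in [BGN], the Betti numbers of these links can be read off from the algorithm of Milnor and Orlik [MO]. Consider, for instance, the series $\mathbf w=(2,k,k,k,3k-1)$ and $d=6k$, with $k\ge3$ odd. One quasi-smooth member is
$$f=z_0^{3k}+z_1^6+z_2^6+z_3^6+z_0z_4^2 .$$
Write $\Lambda_j$ for the divisor of $t^j-1$. The characteristic polynomial of the monodromy has divisor
$$(\Lambda_6-1)^3(\Lambda_{3k}+1)=63\Lambda_{6k}+21\Lambda_6-\Lambda_{3k}-1 .$$
So every quasi-smooth polynomial in this series gives a Sasakian-Einstein 7-manifold with $b_3=82$. None of them satisfies the inequality $d<\frac43w_0w_1$ of [BGN].

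**Remarks 5.2:** (1) For $n\ge4$, $d>w_n$ and any positive index, Lemmas 2.5 and 3.3(1) alone give K-stability when $dI<n\,w_0w_1$. The existence criterion in the appendix of [BGN] requires $dI<\frac n{n-1}w_0w_1$.

(2) Some bound on the index in terms of the smallest weight is needed. The Lichnerowicz obstruction [GMSY] rules out a Kähler-Einstein metric when $I>nw_0$. We have not determined what happens in general for $\max(1,w_0/2)<I\le nw_0$.
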